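\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{pf}{\par\noindent{\bf Proof.}\ }{\par\bigskip}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\e}{\emptyset}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{On the existence of uncountable\\ non-saturated models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Kueker's conjecture: if every uncountable model of a countable,
complete theory $T$ is $\aleph_0$-saturated, then $T$ is categorical in
$\aleph_0$ or in $\aleph_1$. Thus a countable, complete theory that is
categorical in no infinite power has an uncountable model omitting a
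complete type over a finite set.
\end{abstract}

The omitting types theorem produces countable models, and a larger model
may be forced by its size to realize a non-principal type. In \cite{LS},
Laskowski and Shelah gave, for each $k\ge1$, a countable theory whose
atomic models stop at $\aleph_k$. They also gave one with a non-principal
complete type that is realized as soon as a model contains $\aleph_2$
elements of a certain indiscernible set. The extreme form of this
phenomenon is that uncountability alone forces every type over every
finite set to be realized. That happens when the theory is
$\aleph_0$-categorical or $\aleph_1$-categorical, and Kueker conjectured
that it happens in no other case.

Buechler \cite{Bu} proved the conjecture for superstable theories.
Hrushovski \cite{Hr} proved it for stable theories, for theories that
interpret a linear ordering, and for theories with Skolem functions.
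Shami \cite{Sha} showed that a simple counterexample would eliminate
$\exists^\infty$. Tanovi\'c \cite{Ta} showed that a counterexample with
$\dcl(\e)$ infinite would contain strongly minimal sets and would not
have the strict order property.

Here we prove the conjecture for all countable theories
(Theorem~\ref{main}). The argument has two halves. The first produces a
strongly minimal set $D$ with infinitely many algebraic points
(Theorem~\ref{sm}). The second shows that the whole universe is built
from $D$ in finitely many steps. Both exploit the fact that certain
countable models cannot be prolonged to uncountable ones.

We do not use the partial results just listed, but we borrow ideas from
them. The smallness of $T$, the minimality of its prime models, almost
minimal formulas and the extension argument in Lemma~\ref{generic} go
back to \cite{Hr}. Sequences that are finitely satisfiable in a set of
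constants are used in \cite{Ta}, and Lemma~\ref{exhaust} is related to
the theorem on the strict order property proved there.
Lemma~\ref{obstruction} is a form of Deissler's criterion for minimality
\cite{De}, and co-analysability comes from \cite{HHM}.

\medskip

Until Theorem~\ref{main}, $T$ is a complete theory in a countable
language, with infinite models, such that {\em $T$ is not
$\aleph_0$-categorical and every uncountable model of $T$ is
$\aleph_0$-saturated}. These assumptions survive the naming of finitely
many elements.

We work in a monster model $\C$. The letters $A$ and $B$ denote finite
sets, and juxtaposition denotes union. A formula is identified with the
set it defines, and $\chi(\cdot,m)$ is the set defined by $\chi(x,m)$.
``Definable'' allows parameters, ``almost all'' means all but finitely
many, and a conjugate over $B$ is an image under an automorphism fixing
$B$. We call $b$ {\em isolated over $B$\/} if $\tp(b/B)$ is principal.
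We often use that a definable set contained in a countable set, such as
$\acl(B)$, is finite.

Some uncountable Ehrenfeucht--Mostowski model of $T$ realizes only
countably many types, so $T$ is small. Hence every closed set of types
over $A$ has a dense set of relatively isolated points, and the same
holds over any subset of $\dcl^{\eq}(A)$. In particular there is a prime
model $M_A$ over $A$. It has no proper elementary submodel containing
$A$. Otherwise it would have a proper elementary extension isomorphic to
it over $A$, and iterating $\omega_1$ times would give an uncountable
model atomic over $A$. Such a model is not $\aleph_0$-saturated.

\begin{lemma}\label{obstruction}
Let $\cl$ assign to each finite set $B$ a set $\cl(B)\supseteq B$, in a
way that commutes with automorphisms. Let $M=M_A$ and
$b\in M\setminus\cl(A)$. Then there are $B$ with
$A\subseteq B\subseteq M$ and $m\in M$ such that $b\notin\cl(B)$, but
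$b'\in\cl(Bm')$ whenever $b',m'\in M$, $b'\equiv_Bb$ and $m'\equiv_Bm$.
\end{lemma}

\begin{pf}
Suppose that whenever $A\subseteq B\subseteq M$, $b\notin\cl(B)$ and
$m\in M$, there is $m'\equiv_Bm$ in $M$ with $b\notin\cl(Bm')$. Adding
witnesses one at a time, we obtain an elementary submodel of $M$ that
contains $A$ and not $b$. This is impossible, so for some $B$ and $m$ the
conclusion holds with $b'=b$. The homogeneity of $M$ gives it for every
$b'$.
\end{pf}

An $A$-definable set $\phi\subseteq\C$ is {\em almost minimal over $A$\/}
if $I=\phi\cap\acl(A)$ is infinite and all points of $\phi\setminus I$
have the same type over $A$. This type is not principal, and each of its
formulas holds of almost all points of $I$. By the {\em orbits\/} of $I$
we mean its finite orbits under conjugation over $A$.

\begin{lemma}\label{almost}
Every infinite $A$-definable set $X\subseteq\C$ has a subset that is
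almost minimal over some $B$ with $A\subseteq B\subseteq M_A$.
\end{lemma}

\begin{pf}
Put $M=M_A$. We first find $B$ and an infinite $B$-definable
$Y\subseteq X$ with $Y(M)\subseteq\acl(B)$. If $X(M)\subseteq\acl(A)$,
take $B=A$ and $Y=X$. If not, apply Lemma~\ref{obstruction} to $\acl$ and
some $b\in X(M)\setminus\acl(A)$, obtaining $B_0$ and $m$. Let $Y$ be the
set defined by $\tp(b/B_0)$, and let $B=B_0m$.

Now let $\phi\subseteq Y$ isolate one point of the closed set of
non-algebraic types in $Y$ over $B$. Then $\phi(M)$ is an infinite subset
of $\acl(B)$, so $\phi$ is almost minimal over $B$.
\end{pf}

A {\em scale\/} over $A$ is a sequence $R_0,R_1,\dots$ of pairwise
disjoint, non-empty, $A$-definable subsets of some $\C^k$. The main
example is the list of orbits of an almost minimal set. Given a scale,
call a formula {\em unbounded\/} if it meets infinitely many $R_n$.

For $B\supseteq A$, a type over $B$ is {\em free\/} if all its formulas
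are unbounded, and {\em generic\/} if it is an isolated point of the
closed set of free types. We apply the same words to realizations. Every
unbounded formula over $B$ belongs to a generic type. A {\em generic
sequence\/} over $B$ is a finite sequence $c_1,\dots,c_n$ in which each
$c_i$ is generic over $Bc_1\dots c_{i-1}$.

\begin{lemma}\label{free}
If $c$ is free over $B$ and $m$ is isolated over $B$, then $c$ is free
over $Bm$.
\end{lemma}

\begin{pf}
Let $\eta(y)$ isolate $\tp(m/B)$, and suppose $\psi(c,m)$ holds, with
$\psi$ over $B$. All conjugates of $\psi(\cdot,m)$ over $B$ meet the same
sets $R_n$. Their union is defined by
$\exists y(\eta(y)\wedge\psi(x,y))$, which is in $\tp(c/B)$ and so is
unbounded. Hence $\psi(\cdot,m)$ is unbounded.
\end{pf}

\begin{lemma}\label{generic}
Fix a scale over $A$ and let $B\supseteq A$. Then every tuple is isolated
over $B\bar c$ for some generic sequence $\bar c$ over $B$.
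\end{lemma}

\begin{pf}
Let $K$ be the set of tuples for which this holds. It contains the empty
tuple and is closed under subtuples and under conjugation over $B$. It
has two further closure properties.

(1) {\em If $m\in K$ and $b$ is isolated over $Bm$, then $mb\in K$.}
Indeed, $m$ lies in a copy of some $M_{B\bar c}$, and $\tp(b/Bm)$ is
realized there.

(2) {\em If $m\in K$ and $c$ is generic over $Bm$, then $mc\in K$.}
Let $\bar c$ witness $m\in K$, put $B'=B\bar c$, and let $\eta(y)$
isolate $\tp(m/B')$. The formula isolating $\tp(c/Bm)$ among the free
types belongs to a generic type over $B'm$. So after conjugating $c$ over
$Bm$ we may assume that $c$ is generic over $B'm$, as witnessed by
$\tau(x,m)$, say.

Suppose $c'$ is free over $B'$ and $\eta(m')\wedge\tau(c',m')$ holds. By
Lemma~\ref{free}, $c'$ is free over $B'm'$, and therefore
$c'm'\equiv_{B'}cm$. It follows that $c$ is generic over $B'$ and that
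$\eta(y)\wedge\tau(c,y)$ isolates $\tp(m/B'c)$. This proves (2).

Now let $S\supseteq B$ be a countable set all of whose finite tuples are
in $K$, and write it as an increasing union of finite sets
$S_n\supseteq B$. Given a consistent formula over $S$, we can choose an
increasing sequence of principal types over the $S_n$, for large $n$,
that contain it. By (1), a realization of their union can be added to $S$
without leaving $K$. In the same way we can choose an increasing sequence
of generic types over the $S_n$. By (2), a realization of their union can
be added to $S$, and it is not already a tuple from $S$.

In $\omega_1$ such steps we obtain an uncountable model containing $B$,
all of whose finite tuples are in $K$. This model is
$\aleph_0$-saturated, so every tuple is in $K$.
\end{pf}

The following three lemmas restrict the ways in which finite definable
sets can grow.

\begin{lemma}\label{exhaust}
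\begin{enumerate}
\item There are no formula $\chi(x,y)$ and infinite set $J\subseteq\C$
such that every finite subset of $J$ is contained in a finite set of the
form $\chi(\cdot,m)$.
\item If $\chi(x,y)$ is over $A$ and $\chi(\cdot,m)\cap\acl(A)$ is
infinite, then there is a formula $\sigma\in\tp(m/A)$ such that
$\chi(\cdot,m')$ is infinite for every $m'\in\sigma$.
\end{enumerate}
\end{lemma}

\begin{pf}
(i) Suppose otherwise. Then there are finite sets $F_j=\chi(\cdot,m_j)$,
$j<\omega$, such that infinitely many points lie in almost all $F_j$.
Passing to a subsequence, we may assume that every point lies either in
almost all $F_j$ or in finitely many. Let $J'$ be the set of points of
the first kind. For each $j$ we have $F_j\cap J'=F_j\cap F_k$ for all
large $k$. So, after replacing $\chi$ by $\chi(x,y)\wedge\chi(x,y')$ and
thinning out again, we may assume $F_0\subsetneq F_1\subsetneq\cdots$.

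Put $n^*=n\cdot|F_n|^n$, and let $(a,a^*)$ realize the limit of the types
$\tp(m_n,m_{n^*})$ along a non-principal ultrafilter. Let
$X=\chi(\cdot,a)$ and $P=\{y:\chi(\cdot,y)\subseteq\chi(\cdot,a^*)\}$.
Write $y<y'$ for $\chi(\cdot,y)\subsetneq\chi(\cdot,y')$. Every non-empty
definable subset of $P$ has a $<$-minimal element, since this is a
first-order scheme true of each $(m_n,m_{n^*})$. Consequently, a subset
of $P$ defined by a principal type over a set containing $a,a^*$ is an
antichain.

The set $X$ is infinite, so it has a subset that is almost minimal over
some $A\supseteq aa^*$. Apply Lemma~\ref{generic} to the orbits of this
subset. We find that each point of $P$ lies in an antichain
$\theta(\cdot,\bar c)$, where $\theta$ is over $A$ and $\bar c$ is a
tuple from $X$. For fixed $\theta$, the union of the antichains of this
form is definable. By compactness, finitely many formulas
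$\theta_1,\dots,\theta_l$ suffice, and we may assume that $\bar c$ has
the same length $k$ in all of them.

That such a covering exists, for some choice of the parameters, is a
first-order property of $(a,a^*)$. Hence for arbitrarily large $n$ the
chain $m_0<\dots<m_{n^*}$ is covered by $l\cdot|F_n|^k$ antichains. This
is absurd once $n\ge k,l$.

(ii) Let $J=\chi(\cdot,m)\cap\acl(A)$. For finite $J_0\subseteq J$, the
statement ``some conjugate of $J_0$ over $A$ is contained in
$\chi(\cdot,y)$'' is a formula in $\tp(m/A)$. If it holds of some $m'$
with $\chi(\cdot,m')$ finite, then $J_0$ itself is contained in a finite
instance of $\chi$. By (i), this fails for some $J_0$.
\end{pf}

\begin{lemma}\label{over}
If $X\subseteq\C$ is infinite and $A$-definable, then every tuple is
isolated over $A\bar d$ for some tuple $\bar d$ from $X$.
\end{lemma}

\begin{pf}
By Lemma~\ref{generic} it is enough to find a scale over $A$ inside some
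$X^k$. If there is none, each $X^k$ meets only finitely many types over
$A$. Then $X\cap\acl(AF)$ is finite for every finite $F\subseteq X$.

Let $M=M_A$. By Lemma~\ref{almost} there are a tuple $a$ from $M$ and a
set $\phi(\cdot,a)\subseteq X$ that is almost minimal over $Aa$. Its
points in $M$ are its algebraic points. List their orbits as
$O_0,O_1,\dots$, with canonical parameters $o_i\in\dcl^{\eq}(Aa)$.

Fix $n$. The condition
\[
y\equiv_Aa\quad\mbox{and}\quad O_0\cup\dots\cup O_n\subseteq\phi(\cdot,y)
\]
is a consistent formula over $C=A\cup\{o_i:i<\omega\}$. It is therefore
implied by a formula $\psi(y)$ that isolates a complete type over $C$.
Say $\psi$ is over $Ao_0\dots o_k$, and put $F=O_0\cup\dots\cup O_k$. Let
$a'\in M$ satisfy $\psi$.

Suppose $O_i$ meets $\phi(\cdot,a')$. The points of $\phi(\cdot,a')$ in
$M$ are algebraic over $Aa'$, so $O_i$ meets a finite $Aa'$-definable
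set. By the choice of $\psi$, it meets every conjugate of this set over
$AF$. By P.~M.~Neumann's lemma, $O_i$ meets $\acl(AF)$. This can happen
for only finitely many $i$.

Thus $\phi(\cdot,a)\cap\phi(\cdot,a')$ has finitely many points in $M$,
and so is finite. It contains $O_0\cup\dots\cup O_n$. As $n$ was
arbitrary, this contradicts Lemma~\ref{exhaust}(i).
\end{pf}

\begin{lemma}\label{uniform}
Let $\phi$ be almost minimal over $A$, let $c\in\phi\setminus\acl(A)$,
and let $\chi(x,y)$ be over $A$, with $x$ a single variable. If
$\chi(\cdot,c)$ is infinite, then $\chi(\cdot,e)$ is infinite for almost
all $e\in\phi\cap\acl(A)$.
\end{lemma}

\begin{pf}
We may assume $A=\e$. Put $I=\phi\cap\acl(\e)$ and $X_y=\chi(\cdot,y)$,
and use the orbits of $I$ as the scale. Suppose that $X_c$ is infinite
while $X_e$ is finite for infinitely many $e\in I$.

Let $b$ be generic over $c$, and let $\nu(x,c)$ isolate its type among
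the free types, where $\nu(x,y)$ implies $\phi(x)$. By Lemma~\ref{over}
there are a tuple $\bar d$ from $X_c$ and a formula $\theta(x,\bar d,c)$
isolating $\tp(b/c\bar d)$. No point of $I$ satisfies this formula. Write
$u\sim_yu'$ if $\theta(u,\bar z,y)\leftrightarrow\theta(u',\bar z,y)$
holds for all tuples $\bar z$ from $X_y$. Then $b\not\sim_cu$ for every
$u\in I$. Let
\[
G(u,u')=\{y\in\phi:\nu(u',y)\mbox{ and }u\sim_yu'\}.
\]

We claim that for each $u\in I$, the set $G(u,u')$ is finite for almost
all $u'\in I$. Let $O$ be the orbit of $u$. The formula ``$\nu(x,c)$, and
$x\sim_cv$ for some $v\in O$'' is over $c$ and is false of $b$. So it
belongs to no free type, and meets only finitely many orbits. If
$u'\in I$ lies outside these orbits, then no conjugate of $c$ is in
$G(u,u')$. Hence $G(u,u')\subseteq I$, and the claim follows.

Since $\nu(\cdot,c)\cap I$ is infinite, Lemma~\ref{exhaust}(ii) shows
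that $\nu(\cdot,e)$ is infinite for almost all $e\in I$. Choose
$e_0,e_1,\dots\in I$ in distinct orbits, with $X_{e_i}$ finite and
$\nu(\cdot,e_i)$ infinite. Each $\nu(\cdot,e_i)$ contains a point of
$\phi\setminus I$, and all such points are conjugate. So, replacing each
$e_i$ by a conjugate, we may assume that one point
$b^*\in\phi\setminus I$ lies in every $\nu(\cdot,e_i)$.

Fix $n$ and let
\[
Y=\{u:\nu(u,e_i)\mbox{ and }u\sim_{e_i}b^*\mbox{ for all }i\le n\}.
\]
As the sets $X_{e_i}$ are finite, $Y$ is definable over $\acl(\e)$. It
contains $b^*$, so by Lemma~\ref{free} it has infinitely many points in
$I$. By the claim there are $u,u'\in Y\cap I$ with $G(u,u')$ finite, and
this set contains $e_0,\dots,e_n$. This contradicts
Lemma~\ref{exhaust}(i).
\end{pf}

We now work towards a strongly minimal set. Two observations will be used
more than once.

\begin{lemma}\label{two}
Let $\phi$ be almost minimal over $B$ and let
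$c\in\phi\setminus\acl(B)$.
\begin{enumerate}
\item If $b\in\acl(Bc)\setminus\acl(B)$, then some formula in $\tp(b/B)$
belongs to no other non-algebraic type over $B$.
\item Suppose $\chi(x,y)$ is over $B$, the set $\chi(\cdot,c)$ is almost
minimal over $Bc$, and $b\in\chi(\cdot,c)\setminus\acl(Bc)$. If
$\chi(\cdot,c)\cap\acl(B)$ is infinite, then so is
$\chi(b,\cdot)\cap\acl(B)$.
\end{enumerate}
\end{lemma}

\begin{pf}
(i) Let $\psi(x,c)$ isolate $\tp(b/Bc)$, with every $\psi(\cdot,y)$
finite. The formula $\exists y(\phi(y)\wedge\psi(x,y))$ is as required.

(ii) Suppose not. Then for almost all $e\in\phi\cap\acl(B)$, the set
$\chi(\cdot,e)$ contains no realization of $\tp(b/B)$. For such $e$, the
set $\chi(\cdot,e)\cap\chi(\cdot,c)$ is contained in $\acl(Bc)$ and so is
finite. By Lemma~\ref{free}, every finite subset of
$\chi(\cdot,c)\cap\acl(B)$ is contained in $\chi(\cdot,e)$ for infinitely
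many $e\in\phi\cap\acl(B)$. This contradicts Lemma~\ref{exhaust}(i).
\end{pf}

\begin{lemma}\label{trace}
Let $\phi$ be almost minimal over $\e$ and let $I=\phi\cap\acl(\e)$. Then
every infinite definable subset of $\phi$ has infinitely many points in
$I$.
\end{lemma}

\begin{pf}
The words free and generic refer to the orbits of $I$. Call $B$ {\em
good\/} if it satisfies the following two conditions.
\begin{itemize}
\item[(H)] Every $b\in\phi\setminus\acl(B)$ is free over $B$.
\item[(R)] If $c$ is generic over $B$, $b\in\phi$ and $c\in\acl(Bb)$,
then $b\in\acl(Bc)$.
\end{itemize}
Under (H), every point generic over $B$ lies in a subset of $\phi$ that
is almost minimal over $B$.

It suffices to show that every generic sequence $\bar c$ over $\e$ is
good. For then any tuple $m$ is isolated over such a $\bar c$ by
Lemma~\ref{generic}, and (H) passes from $\bar c$ to $\bar cm$ by
Lemma~\ref{free}. So every infinite $m$-definable subset of $\phi$ is
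unbounded.

The empty set clearly satisfies (H). Suppose that $b$ and $c$ violate (R)
over $\e$. Choose $\chi(x,y)$ true of $(b,c)$, implying $\phi(x)$, and
with every $\chi(x,\cdot)$ finite. As $\chi(\cdot,c)$ is infinite,
Lemma~\ref{uniform} shows that $\chi(\cdot,e)$ contains a conjugate of
$b$ for almost all $e\in I$. Then $\chi(b,\cdot)$ meets almost all orbits
of $I$, a contradiction.

Now let $B$ be good and let $c$ be generic over $B$. Choose
$\phi'\subseteq\phi$ almost minimal over $B$ with $c\in\phi'$, and put
$I'=\phi'\cap\acl(B)$. We show that $Bc$ is good.

\medskip
\noindent{\em Proof of\/} (H) {\em for $Bc$.}
If (H) fails, some infinite $Bc$-definable subset of $\phi$ is disjoint
from $I$. After shrinking it, we may assume that it is either defined by
a complete type over $Bc$ or almost minimal over $Bc$. Write it as
$\chi(\cdot,c)$, where $\chi(x,y)$ is over $B$ and implies
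$\phi(x)\wedge\phi'(y)$. Fix $b\in\chi(\cdot,c)\setminus\acl(Bc)$. We
will show that $\chi(b,\cdot)$ is finite, which contradicts (R) for $B$.

For $u\in I$, the set $\chi(u,\cdot)$ contains no conjugate of $c$ over
$B$. So it is contained in $I'$ and is finite. By (H), $b$ is free over
$B$. Therefore $\chi(b,\cdot)\cap\acl(B)$ is finite, by
Lemma~\ref{exhaust}(ii).

Suppose first that $\chi(\cdot,c)$ is a complete type over $Bc$. Put
\[
W_y=\bigcup\{\chi(x,\cdot):x\in\chi(\cdot,y)\}.
\]
For almost all $e\in I'$, the set $\chi(\cdot,e)$ contains no realization
of $\tp(b/B)$. For such $e$ it is disjoint from every conjugate of
$\chi(\cdot,c)$ over $B$, so $W_e\subseteq I'$ and $W_e$ is finite. By
Lemma~\ref{uniform}, $W_c$ is finite, and it contains $\chi(b,\cdot)$.

Suppose next that $\chi(\cdot,c)$ is almost minimal over $Bc$. By
Lemma~\ref{two}(ii), almost all points $b'$ of
$\chi(\cdot,c)\cap\acl(Bc)$ lie outside $\acl(B)$. By Lemma~\ref{two}(i)
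and (H), each such $b'$ belongs to a set that is almost minimal over $B$
and has infinitely many points $u\in I$. The sets $\chi(u,\cdot)$ are
finite, so $\chi(b',\cdot)$ is finite by Lemma~\ref{uniform}. Applying
Lemma~\ref{uniform} once more, now to the almost minimal set
$\chi(\cdot,c)$ over $Bc$, we find that $\chi(b,\cdot)$ is finite.

\medskip
\noindent{\em Proof of\/} (R) {\em for $Bc$.}
Let $d$ be generic over $Bc$. We begin by interchanging the roles of $c$
and $d$. By (H) for $Bc$, the point $d$ lies in a set $\nu(\cdot,c)$ that
is almost minimal over $Bc$. Here we take $\nu(x,y)$ to be over $B$ and
to imply $\phi(x)\wedge\phi'(y)$. As $\nu(\cdot,c)\cap I$ is infinite, so
is $\nu(d,\cdot)\cap\acl(B)$, by Lemma~\ref{two}(ii). By
Lemma~\ref{exhaust}(ii) there is $\sigma\in\tp(d/B)$ such that
$\nu(d',\cdot)$ is infinite for all $d'\in\sigma$. Being unbounded,
$\sigma$ contains a point generic over $B$.

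Let $d'\in\sigma$ be any such point and let
$c'\in\nu(d',\cdot)\setminus\acl(Bd')$. Then $c'\equiv_Bc$, and
$d'\notin\acl(Bc')$ by (R) for $B$. Hence $d'c'\equiv_Bdc$. It follows
that $d$ is generic over $B$, that $c\notin\acl(Bd)$, and that
$\nu(d,\cdot)$ is almost minimal over $Bd$.

Now suppose that $b\in\phi$ and $d\in\acl(Bcb)$, but $b\notin\acl(Bcd)$.
Choose $\chi(x,y,z)$ over $B$, true of $(b,c,d)$, implying $\phi(x)$, and
with every $\chi(x,y,\cdot)$ finite. The set $\chi(\cdot,c,d)$ is
infinite. Apply Lemma~\ref{uniform} to $\nu(d,\cdot)$ over $Bd$. It gives
some $e\in\acl(B)$ for which $\chi(\cdot,e,d)$ is infinite. Any
$b'\in\chi(\cdot,e,d)\setminus\acl(Bd)$ has $d\in\acl(Bb')$, and this
contradicts (R) for $B$.
\end{pf}

We quote a basic result of local stability theory, which is valid in any
complete theory (see \cite[Chapter~1, \S2]{Pi}).

\begin{fact}\label{local}
Let $\chi(x,y)$ be a stable formula, $m$ a tuple and
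$B\subseteq\C^{\eq}$. There is a set $Y$ definable over $\acl^{\eq}(B)$
with the following properties. It is a positive Boolean combination of
sets $\chi(\cdot,m_i)$, where each $m_i$ has the same strong type as $m$
over $B$. For every countable $F$ there is $m'\equiv_Bm$ with
$\chi(\cdot,m')\cap F=Y\cap F$.
\end{fact}

\begin{theorem}\label{sm}
For some finite $A$ there is an $A$-definable strongly minimal set
$D\subseteq\C$ such that $D\cap\acl(A)$ is infinite.
\end{theorem}

\begin{pf}
By Lemma~\ref{almost} we may assume that some $\phi$ is almost minimal
over $\e$. Put $I=\phi\cap\acl(\e)$, and let $\chi(x,y)$ imply $\phi(x)$.
By Lemmas~\ref{trace} and~\ref{exhaust}(ii), the condition
``$\chi(\cdot,y)$ is infinite'' is open in the space of types. It is also
closed, so the finite instances of $\chi$ have bounded size.

Apply this to symmetric differences. We see that ``$\chi(\cdot,y)$ and
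$\chi(\cdot,y')$ differ in finitely many points'' is a $\e$-definable
equivalence relation, and that equivalent instances differ in boundedly
many points. Inequivalent instances differ at a point of $I$, and by
compactness at a point of a fixed finite subset of $I$. So there are only
finitely many classes. In particular $\chi$ is stable. By
Fact~\ref{local}, every definable subset of $\phi$ differs in finitely
many points from a set definable over $\acl^{\eq}(\e)$.

Choose $c\in\phi\setminus I$, and $b\notin\acl(c)$ with the same strong
type as $c$. By Lemma~\ref{generic}, $b$ is isolated over $c\bar d$ for
some generic sequence $\bar d$ over $c$. By Lemma~\ref{trace}, every
principal type in $\phi$ is algebraic. So there is a least $k\ge1$ with
$b\in\acl(cd_1\dots d_k)$. Put $A=cd_1\dots d_{k-1}$.

By Lemma~\ref{trace} again, $d_k$ lies in a set that is almost minimal
over $A$. Thus Lemma~\ref{two}(i) gives an infinite $A$-definable set
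$D\subseteq\phi$ whose points outside $\acl(A)$ all realize $\tp(b/A)$.
These points have the same strong type as $c$. Hence every set definable
over $\acl^{\eq}(\e)$ meets $D$ in a finite or cofinite set, and $D$ is
strongly minimal. Finally, $D\cap I$ is infinite by Lemma~\ref{trace}.
\end{pf}

For the second half of the argument we name the parameters of $D$. So $D$
is $\e$-definable and has infinitely many algebraic points. Write
$\lambda(C)=D\cap\acl(C)$, and write $\dim$ for dimension in $D$.

A strongly minimal set is stably embedded. When it has infinitely many
algebraic points, it also has weak elimination of imaginaries, by a
theorem of Lascar and Pillay (see \cite[\S8.4]{TZ}). Hence every
$C$-definable subset of $D^n$ is definable over $\lambda(C)$, and
\[
\dim(\bar z/C)=\dim(\bar z/\lambda(C))
\]
for all tuples $\bar z$ from $D$. Note also that $D(M_B)=\lambda(B)$,
because the non-algebraic type of $D$ over $B$ is not principal.

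\begin{lemma}\label{labels}
Every tuple $b$ is isolated over some tuple from $D$, and $\lambda(b)$
has finite dimension. Moreover, $b$ is isolated over $\e$ if and only if
$\lambda(b)=\lambda(\e)$.
\end{lemma}

\begin{pf}
Apply Lemma~\ref{generic} to the orbits of $\lambda(\e)$. It gives an
independent tuple $\bar c$ from $D$ and a formula $\theta(y,\bar c)$
isolating $\tp(b/\bar c)$. Then
$\lambda(b)\subseteq D(M_{\bar c})=\lambda(\bar c)$. Likewise
$\lambda(b)=\lambda(\e)$ if $b$ is isolated over $\e$.

Conversely, if $\lambda(b)=\lambda(\e)$ then $\bar c$ is independent over
$b$. The statement ``$\theta(y,\bar z)$ holds when $\bar z$ is
independent over $y$'' is first order, and it isolates $\tp(b)$.
\end{pf}

Let $\epsilon$ be a $\e$-definable binary relation on a $\e$-definable
set in $\C^{\eq}$. A definable subset $Y$ of this set is {\em
$(\epsilon,0)$-small\/} if it is covered by finitely many sets
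$\epsilon(a,\cdot)$. It is {\em $(\epsilon,n+1)$-small\/} if it is
covered by a definable family $\{Y_d:d\in D\}$ of $(\epsilon,n)$-small
sets. We call $Y$ {\em co-analysable\/} if it is $(=,n)$-small for some
$n$. The following properties are proved by induction on $n$.
\begin{itemize}
\item[(a)] A finite union of $(\epsilon,n)$-small sets is
$(\epsilon,n)$-small.
\item[(b)] If $\chi(\cdot,m)$ is $(\epsilon,n)$-small, then so is
$\chi(\cdot,m')$ for all $m'$ satisfying some formula in $\tp(m)$. The
parameters of the covering can be chosen in any model containing $m$. (In
the inductive step, compactness gives one formula that works for all the
$Y_d$.)
\item[(c)] The union of a definable family of co-analysable sets, indexed
by a co-analysable set, is co-analysable. (By (b) and compactness, one
$n$ works for the whole family.)
\item[(d)] A co-analysable set meets only countably many types over any
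countable set.
\end{itemize}

By (d), a co-analysable set has ordinal Morley rank, and a formula all of
whose instances are co-analysable is stable. By (b), every co-analysable
set is an instance of such a formula.

From now on, $\cl(C)$ denotes the union of all $C$-definable
co-analysable sets in $\C^{\eq}$. By (b) and (c) this is a closure
operator, and $D\cup\acl^{\eq}(C)\subseteq\cl(C)$. By compactness, a
definable subset of $\cl(B)$ is co-analysable. We need to know that $\cl$
behaves in some respects like algebraic closure.

\begin{lemma}\label{avoid}
Let $Y,Z\subseteq\C$ be co-analysable and let $B\subseteq\C^{\eq}$ be
finite.
\begin{enumerate}
\item If $F\subseteq\C$ is countable and disjoint from $\cl(B)$, then
some conjugate of $Y$ over $B$ is disjoint from $F$.
\item There is no infinite sequence in $Z$ with
$b_i\notin\cl(Bb_0\dots b_{i-1})$ for all $i$.
\item If $Z$ and $B$ are definable over a model $M$, then the canonical
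parameter of $Z$ lies in $\cl(B\bar b)$ for some tuple $\bar b$ from
$Z(M)$.
\item If $Z$ is disjoint from $\cl(B)$, then some conjugate of $Y$ over
$B$ is disjoint from $Z$.
\end{enumerate}
\end{lemma}

\begin{pf}
(i) Write $Y$ as an instance of a formula whose instances are all
co-analysable, and apply Fact~\ref{local}. The set it provides is
co-analysable and definable over $\acl^{\eq}(B)$. So it is contained in
$\cl(B)$ and misses $F$.

(ii) Write $Z=\chi(\cdot,m)$ with $\chi$ stable. Given such a sequence,
apply (i) over $Bb_0\dots b_{n-1}$ to obtain $m_n$ such that
$\chi(b_i,m_n)$ holds exactly when $i<n$. This contradicts stability.

(iii) By (ii), $Z\subseteq\cl(B\bar b)$ for some tuple $\bar b$ from $Z$.
By compactness, $Z$ is contained in a co-analysable set $Z^*$ definable
over $B\bar b$. By (b) we may take $\bar b$ in $M$. Every formula
restricted to $Z^*$ is stable, so $Z$ is definable over $B\bar b$
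together with finitely many points of $Z^*$. These points are in
$\cl(B\bar b)$.

(iv) We argue by induction on the Morley rank $\rho$ of $Z$. Suppose that
every conjugate of $Y=\chi(\cdot,m)$ meets $Z$, and hence meets every
conjugate of $Z$. All conjugates here are over $B$. Let $F$ be the set of
points of $Z$ in some countable model over which $Z$ is definable. Recall
that every definable subset of $Z$ of rank $\rho$ meets $F$. By (i) and
compactness there are conjugates $(Z_i,F_i)$ of $(Z,F)$, for
$i<\omega_1$, such that
\[
F_i\cap\cl\Bigl(B\cup\bigcup_{j<i}F_j\Bigr)=\e .
\]
Let $a_i$ be a tuple of parameters defining $Z_i$.

Choose conjugates $m_0,m_1,\dots$ of $m$ in turn so that, for every $i$,
the set $\chi(\cdot,m_n)$ misses each subset of $Z_i$ that has rank less
than $\rho$ and is definable over $Ba_im_0\dots m_{n-1}$. This is
possible by compactness and the inductive hypothesis, since a finite
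union of such subsets is co-analysable, has rank less than $\rho$, and is
disjoint from $\cl(B)$. Pick $b_{in}\in\chi(\cdot,m_n)\cap Z_i$.

By (ii), for each $i$ there is an $n$ with
\[
b_{in}\in\cl(Bb_{i0}\dots b_{i,n-1})\subseteq\cl(Bm_0\dots m_{n-1}).
\]
So $b_{in}$ lies in a co-analysable set $S_i$ definable over
$Bm_0\dots m_{n-1}$. By the choice of $m_n$, the set $S_i\cap Z_i$ has
rank $\rho$, and therefore $S_i$ meets $F_i$. There are only countably
many possibilities for $S_i$, so a single co-analysable set meets
infinitely many $F_i$. This contradicts (ii).
\end{pf}

Our aim is to show that $M_A\subseteq\cl(A)$ for every $A$. The next
lemma uses the smallness of $T$ to put a failure of this into a symmetric
form, and the one after it rules that form out.

\begin{lemma}\label{reduce}
Suppose $M_A\not\subseteq\cl(A)$. Then for some $B$ there is a set $X$ of
tuples, defined by a principal type over $B$, such that $X$ is not
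co-analysable but $x\in\cl(By)$ whenever $x,y\in X$ and the pair $xy$ is
isolated over $B$.
\end{lemma}

\begin{pf}
Put $M=M_A$ and apply Lemma~\ref{obstruction} to $\cl$, obtaining $B$,
$b$ and $m$. Let $S$ be the set defined by $\tp(b/B)$. Then $S$ is not
co-analysable, and $S(M)\subseteq\cl(Bm')$ for every $m'\equiv_Bm$ in
$M$.

Let $Z_0,Z_1,\dots$ list the subsets of $S$ defined by principal types
over $Bm$. They are co-analysable and they cover $S(M)$. Let
$z_j\in\dcl^{\eq}(Bm)$ be the canonical parameter of $Z_j$. There is a
formula $\psi(y)$ that implies $\tp(m/B)$ and isolates a complete type
over $B\cup\{z_j:j<\omega\}$. Say $\psi$ is over $B'=Bz_0\dots z_k$, and
let $m'\in M$ satisfy it.

We claim that every $Z_j$ is contained in $\cl(B')$. If $Z_j$ is not,
then it is disjoint from $\cl(B')$, since all its points have the same
type over $B'$. Now $Z_j$ has a point in $M$, and so it meets a
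co-analysable set $\chi(\cdot,m')$ with $\chi$ over $B$. The statement
``$\chi(\cdot,y)$ meets $Z_j$'' is a formula over $Bz_j$, so it follows
from $\psi$. Thus every conjugate of $\chi(\cdot,m')$ over $B'$ meets
$Z_j$, contrary to Lemma~\ref{avoid}(iv).

By the claim and Lemma~\ref{avoid}(iii), $S(M)\subseteq\cl(B\bar b)$ for
some tuple $\bar b$ from $S(M)$. By homogeneity the same holds for every
realization of $\tp(\bar b/B)$ in $M$. Let $X$ be the set defined by this
type. It projects onto $S$, so it is not co-analysable. Every pair from
$X$ that is isolated over $B$ has a conjugate in $M$, so $X$ is as
required.
\end{pf}

\begin{lemma}\label{symmetric}
Let $X$ be defined by a principal type over $B$, and suppose that
$x\in\cl(By)$ whenever $x,y\in X$ and $xy$ is isolated over $B$. Then $X$
is co-analysable.
\end{lemma}

\begin{pf}
We may assume $B=\e$. Call a relation {\em open\/} if it is a union of
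$\e$-definable relations. Let $E$ be an open equivalence relation on $X$.
A definable subset of $X$ is {\em small modulo $E$\/} if it is
$(\epsilon,n)$-small for some $n$ and some $\e$-definable
$\epsilon\subseteq E$. By (b) and compactness, this property passes to
the union of a definable family indexed by $D$.

The relation $E_0$ given by $\cl(x)=\cl(y)$ is an open equivalence
relation on $X$, and it contains all isolated pairs. A set that is small
modulo $E_0$ is co-analysable. Suppose, then, that $X$ is not small
modulo $E_0$. By compactness and Zorn's lemma there is a maximal open
equivalence relation $E\supseteq E_0$ modulo which $X$ is not small. We
will enlarge $E$ and reach a contradiction.

The types of $E$-inequivalent pairs from $X$ form a non-empty closed set.
Let $(x_0,y_0)$ realize an isolated point of this set. Its type is not
principal, so by Lemma~\ref{labels} there is
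$d_0\in\lambda(x_0y_0)\setminus\lambda(\e)$. Choose a formula
$\theta(x,y,z)$ true of $(x_0,y_0,d_0)$, implying $x,y\in X$, whose only
solutions with $x,y$ inequivalent are the conjugates of $(x_0,y_0,d_0)$.
Then $\theta(\cdot,\cdot,e)\subseteq E$ for all $e\in\lambda(\e)$.

For a tuple $\bar z$ from $D$, let $E_{\bar z}$ be the equivalence
relation generated by $E$ and the relations $\theta(\cdot,\cdot,d)$ with
$d\in\lambda(\bar z)$. The condition $x\,E_{\bar z}\,y$ is open in
$(x,y,\bar z)$, and $E_{\bar z}=E$ when $\dim(\bar z)=0$. The union $E'$
of all the $E_{\bar z}$ is an open equivalence relation properly
containing $E$. Hence $X$ is $(\epsilon,n)$-small for some $n$ and some
$\e$-definable $\epsilon\subseteq E'$. By compactness there is a formula
$\psi(x,y,\bar z)$, with $\bar z$ ranging over some $D^l$, such that
\begin{equation}\label{psi}
\epsilon(x,y)\rightarrow\exists\bar z\,\psi(x,y,\bar z)
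\qquad\mbox{and}\qquad
\psi(x,y,\bar z)\rightarrow x\,E_{\bar z}\,y .
\end{equation}
For $x\,E'\,y$, let $\delta(x,y)$ be the least dimension of a tuple
$\bar z$ with $x\,E_{\bar z}\,y$. This function satisfies the triangle
inequality and vanishes exactly on $E$.

\medskip
\noindent{\em Claim 1. If $x\,E_{\bar z}\,y$, then
$\delta(x,y)\le\dim(\bar z)-\dim(\bar z/xy)$ and
$\delta(x,y)\le\dim\lambda(xy)$.}

We may assume that $\bar z$ is independent. Write
$\bar z=\bar z_1\bar z_2$, where $\bar z_1$ is a basis of $\bar z$ over
$xy$. Some formula true of $(x,y,\bar z_1,\bar z_2)$ implies both
$x\,E_{\bar z}\,y$ and $\bar z_2\subseteq\acl(xy\bar z_1)$. Since $D$ is
strongly minimal and $\lambda(\e)$ is infinite, this formula also holds
of some $(x,y,\bar z_1',\bar z_2')$ with $\bar z_1'$ from $\lambda(\e)$.
Then $x\,E_{\bar z_2'}\,y$ and $\bar z_2'\subseteq\lambda(xy)$. As
$\bar z_2'$ has length $\dim(\bar z)-\dim(\bar z/xy)$, both inequalities
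follow.

\medskip
\noindent{\em Claim 2. The function $\delta$ is bounded.}

Let $Y\subseteq X$ be $(\epsilon,k)$-small and definable over a finite
set $C$. We show by induction on $k$ that for each $y\in Y$ there is
$a\in X$ with $\epsilon(a,y)$ and
$\dim\lambda(Ca)\le\dim\lambda(C)+k$. By (b), the parameters $w$ of the
covering of $Y$ can be chosen in $M_C$, so that $\lambda(Cw)=\lambda(C)$.
This settles the case $k=0$. If $k>0$, then $y$ lies in an
$(\epsilon,k-1)$-small set definable over $Cwd$ for some $d\in D$, and
$\dim\lambda(Cwd)\le\dim\lambda(C)+1$. So the inductive hypothesis
applies.

Now suppose $x\,E'\,y$, and take $Y=X$ and $C=x$. As $x$ is isolated,
$\dim\lambda(x)=0$. We obtain $a$ with $\epsilon(a,y)$ and
$\dim\lambda(xa)\le n$. Then $x\,E'\,a$, and $\delta(x,a)\le n$ by
Claim~1. Also $\delta(a,y)\le l$ by (\ref{psi}). Hence
$\delta(x,y)\le n+l$.

\medskip
\noindent{\em Claim 3. Each $E_{\bar z}$-class contains only countably
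many $E$-classes.}

Suppose that $y_i\,E_{\bar z}\,x$ for $i<\omega_1$, with the $y_i$
pairwise $E$-inequivalent. Let $h$ be the largest value of $\delta$. All
points of $X$ are conjugate, so there is $u$ with $\delta(x,u)=h$. Let
$\bar w$ be a basis of $\lambda(xu)$. Since $\lambda(x)=\lambda(\e)$, the
tuple $\bar w$ is independent over $x$. After conjugating $u\bar w$ over
$x$, we may assume that $\bar w$ is independent over $x$, $\bar z$ and
all the $y_i$ together.

For each $i$ choose $\bar v_i\in D^h$ with $y_i\,E_{\bar v_i}\,u$. Then
$x\,E_{\bar z\bar v_i}\,u$. By Claim~1, and because
$\dim(\bar z/\bar w)=\dim(\bar z)$,
\[
h\ \le\ \dim(\bar z\bar v_i)-\dim(\bar z\bar v_i/\bar w)
\ =\ \dim(\bar v_i/\bar z)-\dim(\bar v_i/\bar z\bar w).
\]
So $\dim(\bar v_i/\bar z)=h$ and $\bar v_i\subseteq\acl(\bar z\bar w)$.
This last set is countable, so $\bar v_i=\bar v_j=\bar v$ for some
$i\ne j$. Thus $y_i\,E_{\bar v}\,y_j$.

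As $\bar v\subseteq\acl(\bar z\bar w)$ and $\bar w$ is independent over
$\bar zy_iy_j$, we have
\[
\dim(\bar v/y_iy_j)\ \ge\ \dim(\bar v/\bar zy_iy_j)
\ =\ \dim(\bar v/\bar z)\ =\ h .
\]
Claim~1 now gives $\delta(y_i,y_j)=0$. So $y_i\,E\,y_j$, a contradiction.

\medskip
By Claim~3, (\ref{psi}) and compactness, every set $\psi(a,\cdot,\bar z)$
is small modulo $E$. Taking the union over $\bar z\in D^l$, we see that
every set $\epsilon(a,\cdot)$ is small modulo $E$. By induction on $k$,
so is every $(\epsilon,k)$-small set. In particular $X$ is small modulo
$E$, contrary to the choice of $E$.
\end{pf}

It remains to put the two halves together. We drop the standing
assumptions on $T$.

\begin{theorem}\label{main}
Let $T$ be a complete theory in a countable language, with infinite
models. Every uncountable model of $T$ is $\aleph_0$-saturated if and
only if $T$ is categorical in $\aleph_0$ or in $\aleph_1$.
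\end{theorem}

\begin{pf}
The implication from right to left follows from the theorems of
Ryll-Nardzewski and Morley. For the converse, suppose that every
uncountable model is $\aleph_0$-saturated and that $T$ is not
$\aleph_0$-categorical. Take $A$ and $D$ from Theorem~\ref{sm}. Every
uncountable model of $T$ realizes $\tp(A)$, so it is enough to prove
$\aleph_1$-categoricity after naming $A$.

By Lemmas~\ref{reduce} and~\ref{symmetric}, $M_B\subseteq\cl(B)$ for
every finite $B$. By Lemma~\ref{labels}, each element of $\C$ lies in a
copy of $M_{\bar c}$ for some tuple $\bar c$ from $D$. Hence it lies in
$\cl(\bar c)=\cl(\e)$. By compactness, $\C$ is co-analysable.

By (d), $T$ is $\omega$-stable. By (b) and induction on $n$, if
$N\prec N'$ and $D(N)=D(N')$, then every $N$-definable $(=,n)$-small set
has the same points in $N$ as in $N'$. Applied to the universe, this
shows that no model $N$ has a proper elementary submodel containing
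$D(N)$. So every model $N$ is prime and minimal over $D(N)$.

If $N_1$ and $N_2$ have power $\aleph_1$, it follows that $D(N_1)$ and
$D(N_2)$ both have dimension $\aleph_1$. So there is an elementary
bijection between them. It extends to an elementary embedding of $N_1$
into $N_2$, which is onto by minimality. Thus $T$ is
$\aleph_1$-categorical.
\end{pf}

\end{document}
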